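# A subspace theorem for logarithms, and the digits of π and log 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue of the Schmidt–Schlickewei subspace theorem for a class of linear forms whose coefficients are logarithms of algebraic numbers. We deduce that in every integer base the digits of $\pi$, $1/\pi$ and $\log 2$ have superlinear block complexity. In particular, no finite automaton generates the digits of these numbers.

## 1. Introduction

Bailey, Borwein and Plouffe [BBP] showed that remote binary digits of $\pi$ and $\log 2$ can be computed in almost linear time and logarithmic space. Broadhurst [Br] extended this to $\zeta(3)$, $\zeta(5)$ and other constants. How simple can such digit sequences be? The most basic form of this question is whether a finite automaton can produce the $N$th digit from the digits of $N$.

Let $\mathsf p(N)$ be the number of distinct blocks of length $N$ in the base-$b$ expansion of the fractional part of a real number $\xi$. Automatic sequences satisfy $\mathsf p(N)=O(N)$, by Cobham [Co]. For algebraic irrational $\xi$, Adamczewski and Bugeaud [AB] proved $\mathsf p(N)/N\to\infty$ using the subspace theorem. Quantitative refinements are in [BE, St].

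For $\pi$ and logarithms, the best previous results known to me are the following.

* OpenAI [O] proved that $\pi$ has irrationality exponent 2. Liu, Jiang and Zhang [LJZ] proved the same for $\log r$, where $r\ne1$ is a positive rational.
* Chudnovsky [Ch] found the optimal exponent for linear forms in $1$ and several such logarithms.
* By Bugeaud, Kaneko and Kim [BKK], irrationality exponent 2 implies $\limsup \mathsf p(N)/N\ge4/3$.
* Yu [Y1, Y2] proved Ridout's theorem for $\pi$, and deduced $\limsup\mathsf p(N)/N\ge2$ for $\pi$.

These bounds do not exclude finite automata. We prove the following.

**Theorem 1.** *Let $k$ be $\mathbb Q$ or an imaginary quadratic field. Let $\xi\neq0$ be a real number such that $e^{\tau\xi}\in k$ for some $\tau\in k^\times$, or let $\xi=1/\pi$. Then, in every base $b\ge2$:*

*(a) the longest block occurring twice among the first $N$ digits of $\xi$, with overlaps allowed, has length $o(N)$;*

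*(b) $\mathsf p(N)/N\to\infty$;*

*(c) $\limsup \mathsf p(N)/(N(\log N)^\gamma)=\infty$ for every $\gamma<1/5$.*

*In particular, the digit sequence of $\xi$ is not automatic.*

Examples are $\pi$, $\pi\sqrt D$ for positive integers $D$, $\log r$ for positive rational $r\ne1$, and $\arctan r$ for rational $r\ne0$.

### The subspace theorem

Let $k$ be any number field. For a place $v$, embed $k$ in $\mathbb C_v$, which is $\mathbb C$ or $\mathbb C_\ell$ with its usual absolute value $|\cdot|_v$. Put $n_v=[k_v:\mathbb Q_v]/[k:\mathbb Q]$. For vectors, $|x|_v$ is the maximum norm, and $h(x)=\sum_v n_v\log|x|_v$ is the projective height. Exponentials and products of vectors are taken coordinatewise, and $\cdot$ is the standard bilinear pairing.

Fix $d,d'\ge1$, put $n=d+d'$, and write points as $x=(q,p)\in k^d\times k^{d'}$. Fix a homomorphism
$$a:\mathbb Z^{d'}\to(k^\times)^d .$$
A linear form $L$ over $\mathbb C_v$ is **admissible at $v$** if it has one of two types:

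* **Type I.** $L=\nu\cdot q$, with $0\ne\nu\in\mathbb Z^d$.
* **Type II.** $L=\nu\cdot p-\lambda\cdot q$, with $0\neq\nu\in\mathbb Z^{d'}$, $\lambda\in\mathbb C_v^d$ and $e^\lambda=a(\nu)$. If $v$ lies over the prime $\ell$, we require $|\lambda|_v<\ell^{-1/(\ell-1)}$, so that the exponential converges.

A vector $y$ is **$\Gamma$-free** if $\nu\cdot y\ne0$ for every nonzero integer vector $\nu$ with entries in $[-\Gamma,\Gamma]$.

**Theorem 2.** *Let $S$ be a finite set of places. For $v\in S$, let $\mathcal L_v$ be a linearly independent set of forms admissible at $v$. For every $\varepsilon>0$ there is $\Gamma$ such that*
$$\prod_{v\in S}\prod_{L\in\mathcal L_v}\left(\frac{|L(x)|_v}{|x|_v}\right)^{n_v}\le e^{-(n+\varepsilon)h(x)}\tag{1}$$
*has only finitely many solutions $x=(q,p)\in\mathbb P^{n-1}(k)$ with both $q$ and $p$ $\Gamma$-free. In particular, all solutions lie in finitely many proper linear subspaces.*

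For $n=2$ this contains the Roth and Ridout theorems quoted above. It also gives an analogue of Schmidt's theorem on simultaneous approximation. Write $\|\cdot\|$ for the distance to the nearest integer.

**Corollary 3.** *Let $r_1,\dots,r_{d'}$ be multiplicatively independent positive rationals, and let $\varepsilon>0$. Then $q^{1+\varepsilon}\prod_l\|q\log r_l\|>1$ for all sufficiently large integers $q$.*

As with Roth's theorem, the proof does not bound the heights of the exceptional solutions. It says nothing about normality, or about constants of higher weight such as $\zeta(3)$.

### Method and attribution

The framework is the separated-weight method of [O], which builds on Laurent's interpolation determinants. From [O] we take the strategy of proving interpolation through a curve inequality and a blow-up, and the device of truncating logarithms. Interpolation with several torus coordinates appears in [Ch], under hypotheses that exclude the centres we need for $\pi$. Section 2 gives a full proof of the version we need. For $n=2$, Yu [Y1, Y2] obtained divisibility of the determinant by counting independent rows. The passage from repeated blocks to three linear forms is that of [AB].

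The main new step is Lemma 9. We regard the determinant as a polynomial in the approximating points. We show that it vanishes approximately along *every* admissible hyperplane, to an order that is essentially at least $1/n$ of its degree. It can therefore serve as the auxiliary polynomial in a subspace theorem, even though the hyperplanes may be transcendental.

## 2. Interpolation

Let $d,m,K\ge1$ be integers, let $\theta\in[1/2,1)$ be rational, and let $J$ be a finite nonempty set. Put
$$g=d+m,\qquad \Gamma=(4g^3)^g,\qquad w_0=Km .$$
Let $w=(w_1,\dots,w_m)$ be a vector of integers. Assume
$$K>2g^3,\qquad |J|K^d\theta^m\le\tfrac14,\qquad w_i>\Gamma w_{i-1}\quad(1\le i\le m).\tag{2}$$

Let $G=(\mathbb C^\times)^d\times\mathbb C^m$, with coordinates $Y_1,\dots,Y_d,X_1,\dots,X_m$. Fix $\Gamma$-free vectors $q_1,\dots,q_m\in\mathbb C^d$. Fix *centres* $(a_j,c_j)\in G$ for $j\in J$, such that for each $i$ the numbers $c_{ji}$ ($j\in J$) are pairwise distinct. At the $j$th centre we use the formal coordinates $(z,u)$ given by
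$$Y=a_je^z,\qquad X_i=c_{ji}+q_i\cdot z+u_i.\tag{3}$$

The **degree** of $Y^hX^\alpha$ is $w_0|h|+w\cdot\alpha$. The **weight** of $z^su^\beta$ is $m|s|+w\cdot\beta/\theta$. Here all exponents are nonnegative, and $|h|$ denotes the sum of the entries of a multi-index.

**Proposition 4.** *There are arbitrarily large integers $H$ with the following property. The Taylor coefficients of weight $<H$, at all centres simultaneously, can be prescribed arbitrarily by a polynomial of degree $\le H$.*

Let $\iota$ run through the $d$ torus indices $l$ and the $m$ additive indices $i$. We use the following notation.

| | torus index $l$ | additive index $i$ |
|---|---|---|
| coordinate $U_\iota$ | $Y_l$ | $X_i$ |
| degree $W_\iota$ | $Km$ | $w_i$ |
| weight $V_\iota$ | $m$ | $w_i/\theta$ |
| vector field $D_\iota$ | $Y_l\partial_{Y_l}+\sum_iq_{il}\partial_{X_i}$ | $\partial_{X_i}$ |
| dual form $\varphi_\iota$ | $dY_l/Y_l$ | $dX_i-\sum_lq_{il}\,dY_l/Y_l$ |

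The $D_\iota$ commute and do not increase degrees. In each chart (3) they are the partial derivatives in $z$ and $u$.

**Lemma 5.** *Let $\mathcal F$ be a set of polynomials of degree $\le N$. Let $Z$ be an irreducible component, of codimension $c\ge1$, of their zero set in $G$. Suppose that $D^\gamma F$ vanishes on $Z$ whenever $F\in\mathcal F$ and $V\cdot\gamma\le N/(2g^2)$. Let $I,I'$ be sets of $c$ indices such that $(dU_\iota)_{\iota\notin I}$ and $(\varphi_\iota)_{\iota\notin I'}$ are bases of $\Omega_{\mathbb C(Z)/\mathbb C}$. Then*
$$[\mathbb C(Z):\mathbb C(U_\iota:\iota\notin I)]\ \prod_{\iota\in I}W_\iota\le(2g^3)^c\prod_{\iota\in I'}V_\iota .$$

*Proof.* Let $\mathcal O$ be the local ring of $G$ along $Z$. Consider the ring homomorphism
$$\mathcal O\to\mathbb C(Z)[[T_\iota:\iota\in I']],\qquad f\mapsto\sum_{\gamma\in\mathbb N^{I'}}(D^\gamma f)|_Z\,\frac{T^\gamma}{\gamma!}.$$
The fields $D_\iota$ with $\iota\in I'$ give a basis of the generic normal space of $Z$. So this map is an isomorphism on residue fields and on cotangent spaces. It is therefore surjective modulo every power of the maximal ideal.

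It sends $\mathcal F$ into the ideal generated by the $T^\gamma$ with $V\cdot\gamma>N/(2g^2)$. The number of remaining monomials is at least the volume of the corresponding simplex. Hence
$$\operatorname{length}\mathcal O/(\mathcal F)\ge\frac{(N/2g^2)^c}{c!\prod_{I'}V_\iota}.$$

Put $\mathbb K=\mathbb C(U_\iota:\iota\notin I)$. Then $Z$ defines a closed point of $\mathbb A^c_{\mathbb K}$ with local ring $\mathcal O$. This point is an isolated zero of $c$ general linear combinations of members of $\mathcal F$.

Substitute $U_\iota=\widetilde U_\iota^{W_\iota}$ for $\iota\in I$. This is a finite free extension of rank $\prod_IW_\iota$, and the $c$ equations acquire ordinary degree $\le N$. Bézout's inequality for isolated zeros gives
$$\Big(\prod_IW_\iota\Big)\,[\mathbb C(Z):\mathbb K]\,\operatorname{length}\mathcal O/(\mathcal F)\le N^c.$$
Combine the two bounds and use $c!\le g^c$. ∎

Let $\mathcal C\subset G$ be an irreducible curve, and let $P$ run through the points of its smooth projective model. Put
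$$\deg\mathcal C=\sum_P\max\Big(0,\max_\iota\frac{-\operatorname{ord}_PU_\iota}{W_\iota}\Big),$$
$$\operatorname{mult}\mathcal C=\sum_{P\text{ over a centre}}\min\Big(\min_l\frac{\operatorname{ord}_Pz_l}{m},\ \min_i\frac{\theta\operatorname{ord}_Pu_i}{w_i}\Big).$$

**Lemma 6.** *With $\sigma=1/(2g)$, every such curve satisfies $(1+\sigma)\operatorname{mult}\mathcal C\le\deg\mathcal C$.*

*Proof.* Suppose that $\mathcal C$ violates the inequality.

*Step 1: a subvariety $Z\supset\mathcal C$.* For large $N$ there is a nonzero polynomial $F$ of degree $\le N$ whose coefficients of weight $<(1+2\sigma)N$ vanish at all centres. Indeed, the ratio of the number of conditions to the number of unknowns tends to $|J|K^d\theta^m(1+1/g)^g<1$.

Let $V\cdot\gamma\le\sigma N$. If $D^\gamma F$ were nonzero on $\mathcal C$, it would have at least $(1+\sigma)N\operatorname{mult}\mathcal C$ zeros and at most $N\deg\mathcal C$ poles. So it vanishes on $\mathcal C$.

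For $t=0,\dots,g-1$, let $Z_t$ be the common zero set of the $D^\gamma F$ with $V\cdot\gamma\le tN/(2g^2)$. The largest dimension of a component of $Z_t$ containing $\mathcal C$ is nonincreasing in $t$, and it lies between $1$ and $g-1$. Hence some $Z_t$ and $Z_{t+1}$ have a common component $Z\supset\mathcal C$. Lemma 5 applies to $Z$. In Steps 2 and 3, functions and forms are restricted to $Z$.

*Step 2: $\varphi_i=0$ for some additive index $i$.* Let $(Y_l)_{l\in E_0}$ be any transcendence basis of the subfield $\mathbb C(Y_1,\dots,Y_d)$ of $\mathbb C(Z)$. Let $E$ be the set of $i$ such that $dX_i$ is not in the span of $dY_1,\dots,dY_d,dX_1,\dots,dX_{i-1}$. The set $E$ does not depend on $E_0$, and it is unchanged if each $dX_i$ is replaced by $\varphi_i$.

We may therefore take $I=I'$ to be the complement of $E_0\sqcup E$ in Lemma 5. This gives
$$[\mathbb C(Z):\mathbb C(U_\iota:\iota\in E_0\sqcup E)]\ K^{d-|E_0|}\,\theta^{m-|E|}\le(2g^3)^c.$$
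In particular, for every choice of $E_0$,
$$[\mathbb C(Z):\mathbb C(U_\iota:\iota\in E_0\sqcup E)]\le\Gamma.\tag{4}$$
If $|E|=m$, then $c=d-|E_0|$ and we get $K\le2g^3$, contrary to (2). So there is an additive index $i\notin E$.

The form $\varphi_i$ is a combination of the $\varphi_\iota$ with $\iota\in E_0$, or with $\iota\in E$ and $\iota<i$. Suppose that one such $\iota$ has a nonzero coefficient. Then Lemma 5 also applies with $I'=(I\setminus\{i\})\cup\{\iota\}$. Every index has $V/W\le2$, so
$$1\le\Gamma\, V_\iota/V_i\le\Gamma\, w_{i-1}/w_i<1.$$
This is absurd. Hence $\varphi_i=0$, that is,
$$dX_i=\sum_lq_{il}\,dY_l/Y_l.\tag{5}$$

*Step 3: $Y$ and $X_i$ are constant on $Z$.* Suppose that $E_0$ contains an index $l_0$. Let $\mathbb K_0$ be generated over $\mathbb C$ by the $U_\iota$ with $\iota\in(E_0\setminus\{l_0\})\sqcup E$. Then $\mathbb C(Z)/\mathbb K_0$ is a function field in one variable. Choose a place of it at which $Y_{l_0}$ vanishes, and let $\nu_l\in\mathbb Z$ be the order of $Y_l$ there.

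If $Y_l$ is algebraic over $\mathbb K_0$, then $\nu_l=0$. Otherwise $(E_0\setminus\{l_0\})\cup\{l\}$ is a valid choice of $E_0$, and (4) gives
$$|\nu_l|\le[\mathbb C(Z):\mathbb K_0(Y_l)]\le\Gamma.$$
Taking residues in (5) gives $\nu\cdot q_i=0$. Since $\nu_{l_0}>0$, this contradicts $\Gamma$-freeness.

So $E_0$ is empty and $Y$ is constant. By (5), $X_i$ is constant too.

*Step 4: conclusion.* Since $X_i$ is constant on $\mathcal C$, the curve passes through just one centre $(a_j,c_j)$. On $\mathcal C$ we have $z=0$ and $u=X-c_j$. Some $X_{i'}$ is nonconstant on $\mathcal C$. Comparing the zeros and poles of $X_{i'}-c_{ji'}$ gives $\operatorname{mult}\mathcal C\le\theta\deg\mathcal C$. But $(1+\sigma)\theta<1$, because $((1+\sigma)\theta)^m\le e^{1/2}/4$. This is a contradiction. ∎

*Proof of Proposition 4.* Choose a positive integer $R$ such that all $R/W_\iota$ and $R/V_\iota$ are integers. Embed $G$ in projective space by all monomials of degree $\le R$. Let $\overline G$ be the closure and $\mathcal H$ the hyperplane class.

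Let $\mathcal I$ be the ideal sheaf of the finite subscheme defined at each centre by the $z_l^{R/m}$ and the $u_i^{R\theta/w_i}$. Let $f:G'\to\overline G$ be its blow-up, with $\mathcal I\mathcal O_{G'}=\mathcal O(-\mathcal E)$. For the strict transform $\mathcal C'$ of the closure of a curve $\mathcal C\subset G$, we have
$$f^*\mathcal H\cdot\mathcal C'=R\deg\mathcal C,\qquad\mathcal E\cdot\mathcal C'=R\operatorname{mult}\mathcal C .$$
Curves over $\overline G\setminus G$ miss $\mathcal E$, and $-\mathcal E$ is positive on contracted curves. So Lemma 6 shows that $f^*\mathcal H-(1+\sigma)\mathcal E$ is nef.

The class $f^*\mathcal H-t\mathcal E$ is ample for small $t>0$. A nef class plus an ample class is ample [La, Cor. 1.4.10]. Hence $f^*\mathcal H-\mathcal E$ is ample.

For large $N$ we have $f_*\mathcal O(-N\mathcal E)=\mathcal I^N$, and the higher direct images vanish [La, Lemma 5.4.24]. Serre vanishing therefore gives $H^1(\overline G,\mathcal I^N(N))=0$ for large $N$. Thus the sections of $\mathcal O(N)$ surject onto $\mathcal O/\mathcal I^N$.

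For large $N$ these sections come from the ambient projective space, so they are polynomials of degree $\le NR$. Elements of $\mathcal I^N$ contain only monomials of weight $\ge NR$. Take $H=NR$. ∎

## 3. A gap principle

Fix the data $k,d,d',a,S,(\mathcal L_v)$ of Theorem 2. Enlarge $S$, using empty sets $\mathcal L_v$, so that it contains the archimedean places and the coordinates of every $a(j)$ are $S$-units.

**Proposition 7.** *There is a constant $C_0$, depending only on these data, with the following property. Let $\delta\in(0,1/8]$ be rational, and put*
$$m=\lceil C_0\delta^{-2}\log(1/\delta)\rceil,\qquad g=d+m,\qquad\Gamma=(4g^3)^g.$$
*Let $c_{v,L}\ge0$ $(v\in S,\ L\in\mathcal L_v)$ satisfy*
$$\sum_{v,L}n_vc_{v,L}\ge n(1+4\delta).\tag{6}$$
*Call $x=(q,p)\in k^n$ a **solution of level** $w\in\mathbb N$ if $q$ and $p$ are $\Gamma$-free and there are positive reals $R_v$, almost all equal to $1$, such that*
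$$|x|_v\le R_v\ \text{ for all }v,\qquad\sum_vn_v\log R_v\le w,\qquad|L(x)|_v\le R_ve^{-c_{v,L}w}\ \ (v\in S,\ L\in\mathcal L_v).$$
*Then there do not exist $m$ solutions whose levels satisfy $w_1\ge\Gamma^2$ and $w_{i+1}>\Gamma w_i$ for $1\le i<m$.*

The proof occupies the rest of this section. Suppose that $\hat x_i=(\hat q_i,\hat p_i)$, $1\le i\le m$, are such solutions, with associated numbers $R_{iv}$. Decreasing the $c_{v,L}$, we may assume equality in (6).

### 3.1. Parameters

The letter $C$ denotes constants that depend only on the fixed data. They do not depend on $C_0$, $\delta$ or the solutions. Put
$$\theta=1-\delta,\qquad K=\lfloor\tfrac12\theta^{-m/n}\rfloor,\qquad\eta=\frac{\delta^2}{6n},\qquad A=\theta^{1-1/n}e^{-\eta},\qquad A'=(1-2\eta)A .$$

For $C_0\ge1$ we have $m\le2C_0\delta^{-3}$ and $e^{-\eta m}\le\delta^{C_0/(6n)}$. So for any given $C$, a sufficiently large $C_0$ ensures, for all $\delta\le1/8$, that
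$$Cm^{3d}e^{-\eta m}\le\eta,\qquad\eta m\ge C.\tag{7}$$
We use (7) for finitely many constants $C$, and choose $C_0$ accordingly.

Since $\theta^{-m/n}\ge e^{\eta m}$, we obtain
$$K\ge\tfrac14\theta^{-m/n}>2g^3,\qquad K^n\theta^m\le\tfrac14,\qquad K\le2^m,\qquad Km<\Gamma .$$

Also $A'\ge\theta^{1-1/n}-3\eta\ge\theta+\theta\delta/n-3\eta$. Hence
$$n(1+4\delta)(A'-\theta)\ge(1+4\delta)(1-\delta)\delta-\delta^2\ge\delta+\delta^2.\tag{8}$$

### 3.2. The determinant

Let $J=\{0,\dots,K-1\}^{d'}$. For *variable* points $x_i=(q_i,p_i)$ we form a matrix as follows. Its rows are the triples $(j,s,\beta)$ with $j\in J$ and $m|s|+w\cdot\beta/\theta<H$. Its columns are the monomials $F=Y^hX^\alpha$ with $Km|h|+w\cdot\alpha\le H$. Its entries are the coefficients
$$[z^su^\beta]\ F\big(a(j)e^z,\ (j\cdot p_i+q_i\cdot z+u_i)_{i\le m}\big).\tag{9}$$

Embed $k$ in $\mathbb C$. At $x_i=\hat x_i$ the hypotheses of Section 2 hold; the numbers $j\cdot\hat p_i$ are distinct because $\hat p_i$ is $\Gamma$-free. By Proposition 4, the specialized matrix has full row rank for arbitrarily large $H$. From now on $H$ is such an integer, large in terms of everything else.

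The number of rows is
$$M\sim\frac{K^{d'}\theta^mH^g}{g!\,m^d\,w_1\cdots w_m}.\tag{10}$$
In particular $\log M!=o(MH)$. Choose $M$ columns whose determinant $\Delta(x_1,\dots,x_m)$ satisfies $\Delta(\hat x)\ne0$. This is a polynomial with coefficients in $k$.

The entry (9) is zero or homogeneous of degree $\alpha_i-\beta_i$ in $x_i$. So $\Delta$ is homogeneous in $x_i$, of degree $N_i=\sum_{\rm columns}\alpha_i-\sum_{\rm rows}\beta_i$. Define $\bar w$ by $\sum_{\rm rows}w\cdot\beta=\bar wMH$. Then
$$0\le\bar w\le\theta,\qquad\sum_iw_iN_i\le(1-\bar w)MH.\tag{11}$$

### 3.3. Places outside $S$

**Lemma 8.** *There is a positive integer $\mathcal D\le e^{CMH/m}$ such that the coefficients of $\mathcal D\Delta$ are $S$-integers.*

*Proof.* Let $T_i=\lfloor w_i/(\theta m)\rfloor$, and let $\Lambda_i(t)$ be the Taylor polynomial of $\log(1+t)$ of degree $T_i$. Put
$$t_l=e^{z_l}-1,\qquad u_i'=u_i+\sum_lq_{il}\big(z_l-\Lambda_i(t_l)\big).$$
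Since $m(T_i+1)>w_i/\theta$, the monomial $t^su'^\beta$ equals $z^su^\beta$ plus terms of larger weight. Modulo terms of weight $\ge H$, this change of basis is unitriangular. So $\Delta$ is unchanged if we replace (9) by
$$[t^su'^\beta]\ a(j)^h(1+t)^h\prod_i\Big(j\cdot p_i+\sum_lq_{il}\Lambda_i(t_l)+u_i'\Big)^{\alpha_i}.$$

Multiplying a column by $\prod_i\operatorname{lcm}(1,\dots,T_i)^{\alpha_i}$ makes its entries polynomials with $S$-integral coefficients. By Chebyshev's bound, this multiplier is at most $\exp(C\sum_i\alpha_iT_i)\le e^{CH/m}$. ∎

### 3.4. Places in $S$

Fix $v\in S$, and complete $\mathcal L_v$ to a basis of linear forms by adding coordinate forms. Use the values $y_{i,L}=L(x_i)$ of the basis forms as variables. Write $\Delta=\sum_{\mathfrak m}\Delta_{\mathfrak m}\mathfrak m$ as a sum over monomials $\mathfrak m$ in these variables. Put
$$\operatorname{wt}_L\mathfrak m=\sum_iw_i\deg_{y_{i,L}}\mathfrak m,\qquad\Omega=(A'-\bar w)MH,\qquad C_1=2n[k:\mathbb Q].$$
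By (8) and (11), $0<\Omega<MH$. By equality in (6), $\sum_Lc_{v,L}\le C_1$.

**Lemma 9.** *(a) Every monomial $\mathfrak m$ satisfies $|\Delta_{\mathfrak m}|_v\le e^{CMH/m}$.*

*(b) If $\operatorname{wt}_L\mathfrak m\le\Omega$ for some $L\in\mathcal L_v$, then $|\Delta_{\mathfrak m}|_v\le e^{-C_1MH}$.*

*Proof.* We use Cauchy's inequalities on polydiscs, which hold over both $\mathbb C$ and $\mathbb C_\ell$. Put $r=1$ if $v$ is archimedean, and $r=\ell^{-2}$ if $v\mid\ell$. Throughout, $y$ is a point with $|y|_v\le1$, so that $|x_i|_v\le C$.

Each column has $|h|\le H/(Km)$ and $|\alpha|\le H/w_1\le H/m^2$. Since $\log K\le m$, every column monomial $F$ satisfies
$$|F(Y,X)|_v\le e^{CH/m}\quad\text{whenever }|Y|_v\le e^{CK}\text{ and }|X|_v\le CK.\tag{12}$$

For (a), apply (12) to (9) on the polydisc $|z|_v\le r$, $|u|_v\le1$. As $|s|<H/m$, each entry has absolute value at most $e^{CH/m}$. So $|\Delta|_v\le M!\,e^{CMH/m}$ on $|y|_v\le1$. Cauchy's inequality in $y$ proves (a).

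For (b), fix $L\in\mathcal L_v$.

*Step 1: deformation towards $L=0$.* Write $x_i=x_i^0+x_i^1$, where $L(x_i^0)=0$ and all the other basis forms vanish at $x_i^1$. Put
$$x_i(t)=(q_i(t),p_i(t))=x_i^0+t^{w_i}x_i^1 .$$
Let $\mathsf M(t)$ be our square matrix at $x(t)$, with row $(j,s,\beta)$ multiplied by $t^{w\cdot\beta}$. Then
$$\det\mathsf M(t)=\sum_{\mathfrak m}\Delta_{\mathfrak m}\,\mathfrak m(y)\,t^{\bar wMH+\operatorname{wt}_L\mathfrak m}.\tag{13}$$
We must bound the coefficients of the powers $t^N$ with $N\le A'MH$.

*Step 2: splitting the matrix.* Suppose first that $L=\nu\cdot p-\lambda\cdot q$ has type II. Write each $j\in J$ as $j=j'+\mu\nu$, with $j'\in J$ and the integer $\mu\ge0$ maximal. Then $\mu<K$. Since $j'-\nu\notin J$, at most $CK^{d'-1}$ values of $j'$ occur. If $L$ has type I, put $j'=j$, $\mu=0$ and $\lambda=0$.

Introduce a variable $\zeta$ and put $\tilde z=z+\zeta\mu\lambda$. For a column $F$, define
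$$\Phi=F\Big(a(j')e^{\tilde z},\ \big(j'\cdot p_i(t)+\mu L(x_i(t))+q_i(t)\cdot\tilde z+t^{w_i}u_i\big)_i\Big).$$
At $\zeta=1$ the torus argument is $a(j)e^z$, because $e^\lambda=a(\nu)$ in type II. The additive arguments are then $j\cdot p_i(t)+q_i(t)\cdot z+t^{w_i}u_i$. So the entries of $\mathsf M(t)$ are the values $[z^su^\beta]\Phi|_{\zeta=1}$.

Put $\rho=2$ if $v$ is archimedean. If $v\mid\ell$, fix $\rho>1$ in $\ell^{\mathbb Q}$ with $\rho|\lambda|_v<\ell^{-1/(\ell-1)}$. By (12), $|\Phi|_v\le e^{CH/m}$ on the polydisc
$$|\zeta|_v\le\rho,\qquad|z|_v\le r,\qquad|u|_v\le1,\qquad|t|_v\le1.$$
So the coefficient of $\zeta^ft^Nz^su^\beta$ has absolute value at most $e^{CH}\rho^{-f}$. It vanishes for $N>H$.

Split $\mathsf M(t)=\mathsf B(t)+\mathsf E(t)+\mathsf T(t)$ by sorting these terms before setting $\zeta=1$:

* $\mathsf B$ collects the terms with $N\le AH$ and $f<mH$;
* $\mathsf E$ collects the terms with $N\le AH$ and $f\ge mH$;
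* $\mathsf T$ collects the terms with $N>AH$.

For $|t|_v\le1$, the entries of $\mathsf B$ and $\mathsf T$ are at most $e^{CH}$ in absolute value. Those of $\mathsf E$ are at most $e^{CH}\rho^{-mH}$.

*Step 3: $\operatorname{rank}\mathsf B(t)\le\eta M$ for every $t$.* The $i$th additive argument of $\Phi$ equals $j'\cdot p_i^0+q_i^0\cdot\tilde z+t^{w_i}\psi_i$, where
$$\psi_i=j'\cdot p_i^1+\mu L(x_i^1)+q_i^1\cdot\tilde z+u_i .$$
The $\psi_i$ depend on neither $t$ nor $F$. Taylor's formula gives
$$\Phi=\sum_{\gamma\in\mathbb N^m}t^{w\cdot\gamma}\,\psi^\gamma\,(\Psi_{j',\gamma}F)(\tilde z),$$
where
$$(\Psi_{j',\gamma}F)(z)=\frac1{\gamma!}(\partial_X^\gamma F)\big(a(j')e^z,\ (j'\cdot p_i^0+q_i^0\cdot z)_i\big).$$

The vector $\tilde z$ is linear homogeneous in $(\zeta,z)$, and the terms of $\mathsf B$ have $f+|s|<2mH$. So every row of $\mathsf B(t)$, viewed as a function of $F$, is a linear combination of the Taylor coefficients of order $<2mH$ of the series $\Psi_{j',\gamma}F$ with $w\cdot\gamma\le AH$. For fixed $\gamma$, we bound the dimension of the span of these linear functionals.

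* *Type II.* There are at most $CK^{d'-1}$ values of $j'$. Each contributes at most $(2mH)^d$ functionals.

* *Type I.* Here $L=\nu\cdot q$, so $\nu\cdot q_i^0=0$ for all $i$. Make a linear change of variables $z=z'\nu+z''$, with $z'$ a scalar and $z''$ in a hyperplane complementary to $\nu$. For $F=Y^hX^\alpha$, the series $\Psi_{j',\gamma}F$ is $e^{(h\cdot\nu)z'}$ times a series in the $d-1$ variables $z''$. The integer $h\cdot\nu$ takes at most $CH/K$ values. So each of the $K^{d'}$ values of $j'$ contributes dimension at most $C(H/K)(2mH)^{d-1}$.

In both cases the dimension is at most $CK^{d'-1}(mH)^d$. The number of $\gamma$ is asymptotic to $(AH)^m/(m!\,w_1\cdots w_m)$. Using (10), the bound $g!/m!\le Cm^d$, and (7), we get
$$\frac{\operatorname{rank}\mathsf B(t)}M\le\frac{Cm^{3d}}K\Big(\frac A\theta\Big)^m=\frac{Cm^{3d}\,\theta^{-m/n}}K\,e^{-\eta m}\le4Cm^{3d}e^{-\eta m}\le\eta .$$

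*Step 4: expansion by rows.* Expand $\det\mathsf M(t)$ into $3^M$ determinants, each row being taken from $\mathsf B$, $\mathsf E$ or $\mathsf T$.

A determinant with more than $\eta M$ rows from $\mathsf B$ vanishes, by Step 3.

A determinant with at most $\eta M$ rows from each of $\mathsf B$ and $\mathsf E$ has at least $(1-2\eta)M$ rows from $\mathsf T$. It therefore contains only powers $t^N$ with $N>A'MH$.

The remaining determinants have more than $\eta M$ rows from $\mathsf E$. On $|t|_v\le1$, their sum is bounded by
$$3^MM!\,e^{CMH}\rho^{-\eta mMH}\le e^{-C_1MH},$$
by the second inequality of (7).

So for $N\le A'MH$, the coefficient of $t^N$ in (13) has absolute value at most $e^{-C_1MH}$, for every $y$ with $|y|_v\le1$. Cauchy's inequality in $y$ proves (b). ∎

### 3.5. The product formula

For $v\in S$, the value at $\hat x$ of a monomial $\mathfrak m$ of $\Delta$ has absolute value at most
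$$\prod_iR_{iv}^{N_i}\cdot\exp\Big(-\sum_{L\in\mathcal L_v}c_{v,L}\operatorname{wt}_L\mathfrak m\Big).$$
If $\operatorname{wt}_L\mathfrak m>\Omega$ for all $L\in\mathcal L_v$, we bound its coefficient by Lemma 9(a). Otherwise we use Lemma 9(b), together with $\Omega\sum_Lc_{v,L}\le C_1MH$. There are at most $(MH+1)^{mn}=e^{o(MH)}$ monomials. Hence
$$\log|\Delta(\hat x)|_v\le\sum_iN_i\log R_{iv}-\Omega\sum_Lc_{v,L}+CMH/m\qquad(v\in S).$$
Lemma 8 gives
$$\log|\Delta(\hat x)|_v\le\sum_iN_i\log R_{iv}-\log|\mathcal D|_v\qquad(v\notin S).$$

Multiply by $n_v$ and sum over all places. Since $\Delta(\hat x)\in k^\times$, the left sides add up to zero. By (6) and (11), division by $MH$ gives
$$0\le(1-\bar w)-n(1+4\delta)(A'-\bar w)+C/m .$$
The right side increases with $\bar w$, and $\bar w\le\theta$. By (8), it is at most $-\delta^2+C/m$, which is negative by (7). This contradiction proves Proposition 7. ∎

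## 4. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* Choose a rational $\delta\in(0,1/8]$ with $4n\delta<\varepsilon$, and take $m$ and $\Gamma$ from Proposition 7. Suppose that (1) has infinitely many projective solutions with $q$ and $p$ $\Gamma$-free. By Northcott's theorem, their heights tend to infinity.

Choose $C\ge1$ such that $|L(x)|_v\le C|x|_v$ for all the forms. For a solution $x$, put $R_v=C|x|_v$ if $v\in S$, and $R_v=|x|_v$ otherwise. Put
$$w=\Big\lceil\sum_vn_v\log R_v\Big\rceil=h(x)+O(1).$$

Along a subsequence, each quantity $w^{-1}\log(R_v/|L(x)|_v)$ converges to some $c^*_{v,L}\in[0,\infty]$. By (1), $\sum n_vc^*_{v,L}\ge n+\varepsilon$. Choose finite $c_{v,L}\ge0$ satisfying (6), each of them either zero or smaller than $c^*_{v,L}$.

Every sufficiently late member of the subsequence is then a solution of its level $w$, and these levels tend to infinity. This contradicts Proposition 7. ∎

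*Proof of Corollary 3.* Take $k=\mathbb Q$, $S=\{\infty\}$, $d=1$, $a(j)=\prod_lr_l^{j_l}$, and the forms $p_l-q\log r_l$. Suppose that the inequality fails for infinitely many $q$, and let $p_l$ be an integer nearest to $q\log r_l$.

For large $q$, the point $(q,p)$ satisfies (1) with $\varepsilon/2$ in place of $\varepsilon$. The vector $p$ is $\Gamma$-free for large $q$, since the $\log r_l$ are linearly independent over $\mathbb Q$. Finally, $p_1/q$ tends to the irrational number $\log r_1$, so infinitely many projective points occur. This contradicts Theorem 2. ∎

## 5. Digits

Let $\xi$ and $b$ be as in Theorem 1. Constants in this section depend only on $\xi$, $b$, $k$ and $\tau$.

For an integer $Q\ge2$, call a positive integer $\ell$ **$Q$-good** if there are integers $r\ge0$ and $s\ge\ell$ with
$$r+s\le Q\ell,\qquad\|b^r(b^s-1)\xi\|\le b^{-\ell}.$$

**Lemma 10.** *Suppose that the blocks of length $2\ell$ following positions $r$ and $r+s_0$ coincide, where $s_0\ge1$. Then $\ell$ is $Q$-good whenever $r+s_0+\ell\le Q\ell$. In particular, $\ell$ is $Q$-good whenever $\mathsf p(2\ell)+\ell\le Q\ell$.*

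*Proof.* We have $\|b^r(b^{s_0}-1)\xi\|\le b^{-2\ell}$. Let $s$ be the least multiple of $s_0$ with $s\ge\ell$. Then $s-s_0\le\ell-1$, so the integer $(b^s-1)/(b^{s_0}-1)$ is at most $2b^{s-s_0}\le b^\ell$. Multiplying by this integer proves the first claim.

For the second claim, two of the blocks of length $2\ell$ following positions $0,1,\dots,\mathsf p(2\ell)$ must coincide. ∎

**Lemma 11.** *For every $Q\ge2$ there is an integer $\Theta\ge2$, with $\log\Theta=O(Q^2\log^2Q)$, having the following property. Any sequence of $Q$-good integers with $\ell_1\ge\Theta$ and $\ell_{i+1}\ge\Theta\ell_i$ has $O(Q^3\log Q)$ terms.*

*Proof.* We apply Proposition 7 with $n=3$. Write $x_1,x_2,x_3$ for the three coordinates.

* If $e^{\tau\xi}\in k$, take $q=(x_1,x_2)$, $p=x_3$ and $a(j)=(e^{j\tau\xi},e^{-j\tau\xi})$. Put $\Lambda=x_3-\tau\xi(x_1-x_2)$.
* If $\xi=1/\pi$, take $k=\mathbb Q(\mathrm i)$, $\tau=1/(2\mathrm i)$, $q=x_3$, $p=(x_1,x_2)$ and $a\equiv1$. Put $\Lambda=x_1-x_2-2\pi\mathrm i\,x_3$.

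In both cases $k$ has a single archimedean place $\infty$, with $n_\infty=1$, and $\Lambda$ is admissible there. The forms $x_1$ and $x_2$ are admissible at every place. They have type I in the first case, and type II with $\lambda=0$ in the second. Take
$$\mathcal L_\infty=\{\Lambda,x_2\},\qquad\mathcal L_v=\{x_1,x_2\}\quad(v\mid b).$$

Put $\delta=1/(24Q)$. Then $m=O(Q^2\log Q)$ and $\log\Gamma=O(Q^2\log^2Q)$. Let $\Theta=C_2Q\Gamma^2$, where $C_2$ is a sufficiently large integer constant.

Let $\ell\ge\Theta$ be $Q$-good, with associated $r$ and $s$. Put $t=r+s$, let $P$ be an integer nearest to $(b^t-b^r)\xi$, and set
$$x=(b^t,\ b^r,\ \tau P).$$
Since $b^s>\Gamma$ and $P\ne0$, both $q$ and $p$ are $\Gamma$-free.

Put $R_\infty=Cb^t$, with $C$ sufficiently large, and $R_v=\max(1,|\tau|_v)$ at finite places. Then $|x|_v\le R_v$ for all $v$. Moreover
$$|\Lambda(x)|\le R_\infty b^{-t(1+1/Q)},\qquad|x_2|\le R_\infty b^{-s},$$
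$$|x_1|_v\le R_v|b|_v^t,\qquad|x_2|_v\le R_v|b|_v^r\qquad(v\mid b).$$
Let $w=\lceil\sum_vn_v\log R_v\rceil$ and $\kappa=1-1/(16Q)$. Since $w=t\log b+O(1)$ and $t\ge\Theta$, we have $\kappa w\le t\log b$. Also $\ell\log2\le w\le CQ\ell$.

Define the *class* of $\ell$ to be $f=\lfloor4Qs/t\rfloor/(4Q)$. There are at most $4Q+1$ classes. Put $f'=\max(0,\,1-f-1/(4Q))$, so that $s/t\ge f$ and $r/t\ge f'$. For $v\mid b$ put $\epsilon_v=-\log|b|_v/\log b$, so that $\sum_{v\mid b}n_v\epsilon_v=1$.

The inequalities above show that $x$ is a solution of level $w$ for the exponents
$$c_{\infty,\Lambda}=\kappa(1+1/Q),\qquad c_{\infty,x_2}=\kappa f,\qquad c_{v,x_1}=\kappa\epsilon_v,\qquad c_{v,x_2}=\kappa f'\epsilon_v .$$
These exponents depend only on $Q$ and the class. They satisfy (6), because
$$\sum n_vc_{v,L}=\kappa\Big(2+\frac1Q+f+f'\Big)\ge\kappa\Big(3+\frac3{4Q}\Big)\ge3+\frac1{2Q}=3(1+4\delta).$$

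For a sequence as in the statement, the choice of $\Theta$ gives $w_1\ge\Gamma^2$ and $w_{i+1}>\Gamma w_i$. By Proposition 7, each class contains fewer than $m$ terms. So the sequence has fewer than $(4Q+1)m=O(Q^3\log Q)$ terms. ∎

*Proof of Theorem 1.* By Lemma 11, for each fixed $Q$ there are only finitely many $Q$-good integers.

(a) Suppose that, for some $\varepsilon>0$ and infinitely many $N$, a block of length at least $\varepsilon N$ occurs twice among the first $N$ digits. By Lemma 10, $\lfloor\varepsilon N/2\rfloor$ is $Q$-good for all large such $N$, with $Q$ depending only on $\varepsilon$. This is impossible.

(b) Suppose that $\mathsf p(N)/N$ is bounded along an infinite sequence of $N$. Since $\mathsf p$ is nondecreasing, Lemma 10 shows that $\lfloor N/2\rfloor$ is $Q$-good along this sequence, for a fixed $Q$. This is also impossible.

(c) We may assume $0<\gamma<1/5$. Suppose that $\mathsf p(N)=O(N(\log N)^\gamma)$. By Lemma 10, for large $X$ every $\ell\le X$ is $Q$-good, for some $Q=O((\log X)^\gamma)$. Apply Lemma 11 to the powers $\Theta,\Theta^2,\dots$ not exceeding $X$. This gives
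$$\log X=O(Q^5\log^3Q)=O\big((\log X)^{5\gamma}(\log\log X)^3\big),$$
which is false for large $X$.

The final assertion follows from (b) and Cobham's bound $\mathsf p(N)=O(N)$ for automatic sequences. ∎

## References

[AB] B. Adamczewski, Y. Bugeaud, *On the complexity of algebraic numbers I. Expansions in integer bases*, Ann. of Math. 165 (2007), 547–565.

[BBP] D. H. Bailey, P. B. Borwein, S. Plouffe, *On the rapid computation of various polylogarithmic constants*, Math. Comp. 66 (1997), 903–913.

[Br] D. J. Broadhurst, *Polylogarithmic ladders, hypergeometric series and the ten millionth digits of ζ(3) and ζ(5)*, arXiv:math/9803067.

[BE] Y. Bugeaud, J.-H. Evertse, *On two notions of complexity of algebraic numbers*, Acta Arith. 133 (2008), 221–250.

[BKK] Y. Bugeaud, H. Kaneko, D. H. Kim, *On the irrationality exponent of real numbers with low complexity expansion*, arXiv:2510.17177.

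[Ch] G. V. Chudnovsky, *Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent*, arXiv:2611.30820.

[Co] A. Cobham, *Uniform tag sequences*, Math. Systems Theory 6 (1972), 164–192.

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[LJZ] J. Liu, K. Jiang, P. Zhang, *Irrationality exponents of logarithms of positive rational numbers*, arXiv:2610.10192.

[O] OpenAI, *The irrationality exponent of π is 2*, preprint, September 2026, github.com/openai/math.

[St] R. Stephan, *The exponent 1/4 in three complexity bounds: integer bases, continued fractions, and the (3/2)ⁿ steering word*, arXiv:2610.30937.

[Y1] Y.-K. Yu, *The base-b irrationality exponent of π is one*, arXiv:2612.06532.

[Y2] Y.-K. Yu, *Ridout's theorem for π*, arXiv:2612.11441.
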